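\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\St}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Exponential growth of density gradients for the viscous Boussinesq and Stokes-transport systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 2D Boussinesq system with viscosity and no density diffusion, and its inertialess limit, the Stokes-transport system. The known upper bounds for the density gradient are exponential in time, whereas the known examples grow algebraically. We show that in the horizontally periodic strip both systems have smooth bounded solutions whose density gradient grows exponentially for all time. On the torus, no subexponential estimate holds uniformly on bounded sets of smooth data. Finally, a dense set of finite energy data in the strip gives growth at least $\exp(t^\beta)$, for any $\beta<2/3$. The proof uses the periodic Stokeslet to reduce the flow to the dynamics of thin vertical interfaces. These carry travelling waves which stretch the fluid much faster than perturbations of the waves can grow.
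\end{abstract}

{\small\tableofcontents}

\section{Introduction}
When the density of an incompressible fluid does not diffuse, buoyancy can only rearrange it. Its gradient may nevertheless become very large, and this paper is about how fast that can happen. The model is the viscous Boussinesq system
\begin{subequations}\label{B}
\begin{align}
\partial_t\theta+v\cdot\nabla\theta&=0,\\
\partial_tv+v\cdot\nabla v&=\Delta v-\nabla p-\theta e_2,\label{Bb}\\
\nabla\cdot v&=0.
\end{align}
\end{subequations}
Here $\theta$, $v$ and $p$ are the density, the velocity and the pressure. The viscosity has been set to one by rescaling time and amplitudes. Replacing the left-hand side of \eqref{Bb} by zero gives the \emph{Stokes-transport system}. The fluid fills the strip $\Omega=\TT\times\RR$ or the torus $\TT^2$, where $\TT=\RR/2\pi\mathbb Z$.

Global regularity for \eqref{B} is due to Chae \cite{Ch} and Hou \& Li \cite{HL}. The bounds on the solution were then improved by Hu, Kukavica \& Ziane \cite{HKZ}, Ju \cite{Ju} and Kukavica \& Wang \cite{KW}. The last authors reached
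\begin{equation}\label{KW}
\norm{\nabla\theta(t)}_{L^2}\le Ce^{Ct}
\end{equation}
on the torus and in bounded domains. In bounded domains the rate can be made arbitrarily small \cite{KMZ}. In the opposite direction, Kiselev, Park \& Yao \cite{KPY} found smooth solutions for which this norm grows, along a sequence of times, at least like $t^{1/6}$ on the torus and $t^{1/10}$ in the plane.

For the Stokes-transport system, global well-posedness is proved in \cite{Le,Gr} and the stability of stratified states in \cite{DGL}. Gancedo, Granero-Belinch\'on, Hu, Salguero \& Yao \cite{GGHSY} recently showed that the length or the curvature of certain unstable interfaces in $\Omega$ grows without bound. To our knowledge, neither system was known to have a smooth solution with faster than polynomial growth, and it was open whether the exponential in \eqref{KW} is necessary.

Our approach comes from the work of Gancedo, Granero-Belinch\'on \& Salguero \cite{GGS}. They computed the Stokeslet of $\Omega$ in closed form and used it to replace the two-fluid Stokes problem by an equation for the interface. At a horizontal interface its linearization is a Fourier multiplier, which produces weak damping or growth. We apply this reduction to \emph{vertical} interfaces. There the same kernel produces waves that neither decay nor grow, so they can keep stirring the fluid between the interfaces.

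Several other ideas are borrowed. Perturbing a flow with a hyperbolic point is the method of Denisov \cite{De} and Zlato\v s \cite{Zl} for the Euler equations. Expanding an interfacial wave speed in the Reynolds number goes back to Yih \cite{Yih}. Our stability functional is of the energy-Casimir type introduced by Arnold \cite{Ar}. Distant pieces of data are added up as in Bourgain \& Li \cite{BL}, and the passage from long time growth to generic growth is in the spirit of Hani \cite{Ha}.

\section{Main results and methodology}
The three results below hold both for \eqref{B} and for the Stokes-transport system. In the latter case the datum is $\theta_0$ alone. We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives.

\begin{theo}[Exponential growth for all time]\label{T1}
There are data in $C_b^\infty(\Omega)$ and constants $\lambda,C>0$ such that the global smooth solution satisfies
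$$
e^{\lambda t}\le\sup_{x\in\Omega}\norm{\nabla\theta(t)}_{L^2(B_1(x))}\le2\norm{\nabla\theta(t)}_{L^\infty}\le e^{Ct}
$$
for all large $t$. The data are a travelling wave plus a density perturbation which decays exponentially as $|x_2|\to\infty$. They can be taken arbitrarily small in any given $C^m$ norm.
\end{theo}

On the torus we obtain that the exponential in \eqref{KW} cannot be replaced by a subexponential function, if the constants are to depend only on norms of the data.

\begin{theo}[Sharpness of the exponential estimate on the torus]\label{T2}
There are $\lambda>0$ and a family of mean zero data on $\TT^2$, indexed by large $T$ and bounded in every $C^m$, whose solutions satisfy
$$
\norm{\nabla\theta(t)}_{L^2(\TT^2)}\ge e^{\lambda T},\qquad T/2\le t\le T.
$$
\end{theo}

For finite energy, growth beyond every polynomial is the typical behavior. Let $\mathcal H^m$ be the space of data in $H^m(\Omega)$ with divergence free velocity, and let $\mathcal H^\infty$ be the Fr\'echet space $\bigcap_m\mathcal H^m$.

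\begin{theo}[Generic growth of finite energy solutions]\label{T3}
Let $3\le m\le\infty$ be an integer or infinity, and let $0<\beta<2/3$. For a dense set of data in $\mathcal H^m$,
$$
\norm{\nabla\theta(t)}_{L^2(\Omega)}>e^{t^\beta}
$$
for all large $t$. For a residual set of data this holds along a sequence $t_j\to\infty$.
\end{theo}

The proofs rest on the comparison of two rates. In Sections \ref{S4} and \ref{S5} we construct smooth travelling waves of small amplitude $a$ on thin vertical transition layers. Inertia generally amplifies or damps such waves, but a suitable choice of the densities cancels this effect exactly. Each wave has a hyperbolic stagnation point with stretching rate comparable to $a^{1/2}$. In Section \ref{S6} we show that perturbations grow in $L^2$ at rate at most $a^{3/4}$. Thus a density perturbation of size $e^{-2a^{3/4}T}$ leaves the velocity almost unchanged up to time $T$, while its gradient is multiplied by $e^{a^{1/2}T/C}$ (Section \ref{S7}). The Stokeslet decays exponentially, so different values of $T$ can be used at different heights of the strip (Section \ref{S8}).

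We do not obtain an exponential rate for a single solution on the torus or with finite energy. The data in Theorems \ref{T1} and \ref{T3} are not compactly supported.

\section{The periodic Stokeslet and the rescaled system}\label{S3}
We call $(\rho,\psi)$ \emph{symmetric} if $\rho$ is even and $\psi$ is odd in $x_1$. For symmetric pairs and a Reynolds number $R\ge0$ we consider
\begin{equation}\label{R}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad R(\partial_t\omega+u\cdot\nabla\omega)=\Delta\omega-\partial_1\rho,
\end{equation}
where $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ and $\omega=\Delta\psi$. If $R>0$, then
\begin{equation}\label{scale}
\theta(t)=R\rho(Rt),\qquad v(t)=Ru(Rt)
\end{equation}
solves \eqref{B}. If $R=0$, then \eqref{R} is the Stokes-transport system. It is invariant under \eqref{scale} with any positive factor, and $\psi_0$ is not part of the data.

\subsection{Thin layers}
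For $R=0$ we have $\psi=H*\rho$, where $\Delta^2H=\partial_1\delta$. We write $\St\rho=\nabla^\perp H*\rho$. The kernel $\nabla^\perp H$ is the second column of the Stokeslet of \cite[Section 3]{GGS}, where it is shown that
$$
H=-\frac1{4\pi}\sum_{n\ge1}\frac{1+n|x_2|}{n^2}e^{-n|x_2|}\sin nx_1,\qquad
\partial_2H=\frac{x_2\sin x_1}{8\pi(\cosh x_2-\cos x_1)},
$$
$$
\partial_1H=\frac1{8\pi}\Big(\log\big(2(\cosh x_2-\cos x_1)\big)-\frac{x_2\sinh x_2}{\cosh x_2-\cos x_1}\Big).
$$
With $|x|$ the distance to the origin in $\Omega$, it follows that
\begin{equation}\label{ker}
|H|+|\nabla H|\le C\Big(1+\log_+\frac1{|x|}\Big)e^{-|x_2|/2},\qquad|\nabla^2H|\le\frac C{|x|}e^{-|x_2|/2}.
\end{equation}
For a function $\eta(x_2)$ we set $\EE_b\eta=H*\big(\eta(x_2)(\delta_b+\delta_{-b})(x_1)\big)$. The next lemma replaces a thin layer by an interface.

\begin{lem}\label{thin}
Let $a>0$ be small. Let $w$ be even in $x_1$ and supported in $\big||x_1|-b\big|\le5a$, and put $\eta=\int_0^\pi w\,dx_1$ and $m=\int_0^\pi|w|\,dx_1$. For $j=0,1$ and $|x_1-x_1'|\le5a$,
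$$
|\nabla^jH*w|\le K_0*m,\qquad|\nabla^j\EE_b\eta|\le K_0*|\eta|,
$$
$$
|\nabla^jH*w(x_1,x_2)-\nabla^j\EE_b\eta(x_1',x_2)|\le(K_a*m)(x_2),
$$
where $\norm{K_0}_{L^1(\RR)}\le C$ and $\norm{K_a}_{L^1(\RR)}\le Ca\log(1/a)$.
\end{lem}
\begin{proof}
By \eqref{ker} we can take $K_0=C(1+\log_+|x_2|^{-1})e^{-|x_2|/2}$ and $K_a=\min\{2K_0,\,Ca|x_2|^{-1}e^{-|x_2|/2}\}$.
\end{proof}

\subsection{Bounds that are uniform in the Reynolds number}
\begin{lem}\label{prop}
For every $A\ge1$ there are $R_0,C>0$ with the following properties for $0\le R\le R_0$.

(i) Symmetric data in $C_b^\infty$ with $\norm{\rho_0}_{L^\infty}+\norm{\psi_0}_{C^3}\le A$ give a unique global symmetric solution of \eqref{R} in $C_b^\infty$. It satisfies $\norm{u(t)}_{C^{1,1/2}}\le C$.

(ii) If two such data agree for $|x_2|\le L$, their velocities satisfy
$$
|u-\bar u|(t,x)\le Ce^{Ct+(|x_2|-L)/4}.
$$
\end{lem}
\begin{proof}
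Let $p_t$ be the heat kernel of $\Omega$ minus its mean in $x_1$. The spectral gap of $\TT$ gives
\begin{equation}\label{heat}
\norm{e^{|x_2|/4}\nabla^jp_t}_{L^1}\le C_jt^{-j/2}e^{-t/2}.
\end{equation}
As $\omega$ is odd in $x_1$, for $R>0$ we have
\begin{equation}\label{duh}
\omega(t)=p_{t/R}*\omega_0-\int_0^tp_{(t-\tau)/R}*\nabla\cdot(R^{-1}\rho e_1+u\omega)(\tau)\,d\tau.
\end{equation}
By \eqref{heat}, $\norm{\nabla p_t*F}_{C^{1/2}}\le Ct^{-3/4}e^{-t/2}\norm F_{L^\infty}$. Schauder estimates for odd functions give $\norm u_{C^{1,1/2}}\le C\norm\omega_{C^{1/2}}$. Hence $y(t)=\sup_{\tau\le t}\norm{\omega(\tau)}_{C^{1/2}}$ satisfies $y\le CA+CRy^2$, and it stays bounded if $R_0$ is small. For $R=0$ the bound is elliptic regularity. Local existence by iteration and propagation of higher H\"older norms under this Lipschitz bound are standard. Uniqueness follows from (ii).

For (ii), let $\norm F_*=\sup e^{-|x_2|/4}|F|$. Let $\zeta$ be the transport of $\rho_0-\bar\rho_0$ by $u$, and let $q$ solve
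$$
\partial_tq+u\cdot\nabla q-q\cdot\nabla u=-(u-\bar u)\bar\rho,\qquad q(0)=0.
$$
Taking the divergence shows that $\rho-\bar\rho=\zeta+\nabla\cdot q$. Integration along characteristics gives
$$
\norm{\zeta(t)}_*\le Ce^{Ct-L/4},\qquad\norm{q(t)}_*\le C\int_0^t(\norm q_*+\norm{u-\bar u}_*)\,d\tau.
$$
We subtract the two formulas \eqref{duh}, use $u\cdot\nabla\omega=\operatorname{curl}\operatorname{div}(u\otimes u)$, and apply $\nabla^\perp\Delta^{-1}$. Since $\Delta^{-1}p_t=-\int_t^\infty p_\tau\,d\tau$, the kernels $\nabla^2\Delta^{-1}p_t$ and $\nabla^3\Delta^{-1}p_t$ have weighted norm, as in \eqref{heat}, at most $Ct^{-1/2}e^{-t/2}$. Therefore
$$
\norm{(u-\bar u)(t)}_*\le Ce^{-L/4}+C\sup_{\tau\le t}\big(\norm\zeta_*+\norm q_*+R\norm{u-\bar u}_*\big).
$$
For $R=0$ the same follows from \eqref{ker}. We absorb the last term and apply Gr\"onwall's inequality.
\end{proof}

\section{The linear operator}\label{S4}
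Let $k$ be a large integer and let $s\in[1/2,1]$ be a parameter. Our base state consists of vertical columns:
$$
\rho^0=\sum_{l=1}^2\kappa_l\mathbf 1_{\{|x_1|<b_l\}},\qquad b_1=\frac\pi8,\quad b_2=\frac\pi2,\quad\kappa_1=1,\quad\kappa_2=-\frac74+\frac{16s}{\pi k}.
$$
With $\psi^0=H*\rho^0$, this is a steady solution with velocity $U(x_1)e_2$, where $U=(\psi^0)'$. The function $U''$ equals $\rho^0$ minus its mean. The value of $\kappa_2$ is chosen so that
\begin{equation}\label{U}
U'(b_1)=\frac sk,\qquad U''=\frac{8s}{\pi k}-\mathbf 1_{\{x_1>b_1\}}\ \text{ on }(0,b_2).
\end{equation}
In particular $U(b_1)-U(b_2)=\frac12(3\pi/8)^2+O(1/k)\ge1/2$.

If the interfaces are moved to $|x_1|=b_l+h_l(x_2)$, the Stokes stream function changes to first order by $\EE h=\sum_l\kappa_l\EE_{b_l}h_l$. The periodic Green function of $(\partial_1^2-\xi^2)^2$ is
$$
G_\xi(x)=\sum_{n\in\mathbb Z}\frac{1+\xi|x+2\pi n|}{4\xi^3}e^{-\xi|x+2\pi n|},\qquad\xi>0,
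$$
and $\EE_be^{\pm i\xi x_2}=(G_\xi'(x_1-b)+G_\xi'(x_1+b))e^{\pm i\xi x_2}$. So the linearized contour equation for $R=0$ is $\partial_th+\partial_2Mh=0$, where $M$ is the Fourier multiplier with the real, even symbol
$$
M_{il}(\xi)=U(b_i)\delta_{il}+\kappa_l\big(G_{|\xi|}'(b_i-b_l)+G'_{|\xi|}(b_i+b_l)\big).
$$

\begin{prop}[Linear waves]\label{lin}
If $k$ is large, the following holds uniformly in $s\in[1/2,1]$.

(a) $M(k)$ has real eigenvalues $c_0$ and $c_1\le c_0-1/4$, and $\gamma=c_0-U(b_1)<0$. The right and left eigenvectors $\mathsf r,\mathsf l$ of $c_0$, normalized by $\mathsf r_1=\mathsf l\cdot\mathsf r=1$, equal $(1,0)+O(e^{-k})$. The matrices $(M(jk)-c)^{-1}$ are bounded uniformly in $j\ge2$ and $|c-c_0|\le|\gamma|/4$.

(b) For $j\ne0$ there is a real symmetric matrix $P(j)=P(-j)=I+O(e^{-|j|k})$ such that $P(j)M(jk)$ is symmetric.

(c) Define $\phi$ by $\EE(\mathsf r\cos kx_2)=\phi(x_1)\cos kx_2$. There is $x_c\in(0,b_1)$ with $U(x_c)=c_0$, $U'(x_c)>0$ and $\phi(x_c)<0$.

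(d) Put $Z=(U-c_0)(\phi''-k^2\phi)-U''\phi$. The number
$$
\mathcal I(s)=\mathsf l\cdot\big((G_k*Z)(b_1),(G_k*Z)(b_2)\big)
$$
satisfies $\mathcal I(1/2)<0<\mathcal I(1)$.
\end{prop}
\begin{proof}
We have $G_\xi'(0)=G_\xi'(\pi)=0$. Hence, for $\xi\ge k$,
$$
M_{11}=U(b_1)-\frac\pi{16\xi}e^{-\pi\xi/4}(1+O(e^{-\xi})),\quad M_{22}=U(b_2),\quad M_{12},M_{21}=O(e^{-3\pi\xi/8}).
$$
It follows that $\gamma=-\frac\pi{16k}e^{-\pi k/4}(1+o(1))$ as $k\to\infty$, while $M_{11}(jk)-U(b_1)=o(\gamma)$ for $j\ge2$. This gives (a). For (b), take diagonal entries $1$ and off-diagonal entries $(M_{12}-M_{21})/(M_{11}-M_{22})$.

By \eqref{U}, the equation $U(x_c)=c_0$ has a solution $x_c=b_1+(k\gamma/s)(1+o(1))$, and $U'(x_c)>0$. The eigenvalue equation gives $\phi(b_1)=\gamma$, and $\phi'=-(1+o(1))/(4k)$ on $(x_c,b_1)$. Thus
$$
\phi(x_c)=\gamma\Big(1-\frac1{4s}+o(1)\Big)<0,
$$
which is (c).

For (d), put $x=x_1-b_1$. Up to errors $O(e^{-k/3})$, we have $\mathcal I=\int_{|x|<\pi/8}G_k(x)Z\,dx$, and on this interval
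$$
\phi=-\frac x{4k}e^{-k|x|},\qquad\phi''-k^2\phi=\frac{\operatorname{sgn}x}2e^{-k|x|},\qquad U-c_0=\frac skx+\frac{U''}2x^2.
$$
The constant part of $U''$ contributes an odd integrand. With $y=kx$ we are left with
$$
\frac1{k^6}\int_0^\infty(1+y)\Big(\frac{sy}4-\frac{y^2+y}{16}\Big)e^{-2y}\,dy=\frac{16s-9}{128k^6}.
$$
Hence $\mathcal I(s)=(16s-9)/(128k^6)+O(e^{-k/3})$.
\end{proof}

From now on $k$ is fixed. The constant $C$ and the symbol $O(\cdot)$ may depend on $k$, but not on $a,s,R,T$. Constants that may depend on $a$ are written $C_a$.

\section{Existence of travelling waves}\label{S5}
Fix a smooth function $\Theta$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, with $\Theta'<0$ on $(-1,1)$. Let $\Sigma_i=\{|x_1-b_i|\le5a\}$. We describe symmetric functions by their values for $0\le x_1\le\pi$.

\begin{prop}[Smooth travelling waves]\label{wave}
Let $a>0$ be small and $0\le R\le a$. There are $s\in[1/2,1]$, a speed $c=c_0+O(a^{3/4})$, and a smooth symmetric pair $(\rho_*,\psi_*)$, of period $2\pi/k$ in $x_2$, such that $(\rho_*,\psi_*)(x_1,x_2-ct)$ solves \eqref{R}. Moreover:

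(i) $\norm{\psi_*-\psi^0}_{C^1}\le Ca$. For fixed $a$, every $C^m$ norm of $(\rho_*,\psi_*)$ is bounded uniformly in $R$.

(ii) $\rho_*=\sum_i\kappa_i\rho_{*i}$, where $\rho_{*i}$ equals $1$ to the left of $\Sigma_i$, $0$ to its right, and $\Theta(\Phi_i/a^2)$ in $\Sigma_i$. Here $\Phi_i$ is an affine function of $\Psi=\psi_*-cx_1$, and in $\Sigma_i$
$$
|\Phi_i-(x_1-b_i)|\le3a,\qquad\nabla\Phi_i=e_1+O(a).
$$
\end{prop}
\begin{proof}
We need $\rho$ to be locally a function of $\Psi=\psi-cx_1$, and
\begin{equation}\label{steady}
\psi=H*\rho+R\mathcal Q,\qquad\mathcal Q=\Delta^{-2}\operatorname{curl}\operatorname{div}(\nabla^\perp\Psi\otimes\nabla^\perp\Psi).
\end{equation}

\textbf{Step 1: the fixed point map.} Let $\mathcal X$ be the space of $C^1$ functions that are odd in $x_1$ and have period $2\pi/k$ in $x_2$. Take $N\in\mathcal X$ with $\norm N_{C^1}\le a^{7/4}$. Let $\hat N(j)\in\mathbb C^2$ be the coefficient of $e^{ijkx_2}$ in $(N(b_1,\cdot),N(b_2,\cdot))$, so that $\sum_j|\hat N(j)|\le C\norm N_{C^1}$. Define
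$$
c=c_0-\frac2a\operatorname{Re}\big(\mathsf l\cdot\hat N(1)\big),\qquad\ell(N)=\operatorname{Im}\big(\mathsf l\cdot\hat N(1)\big).
$$
Define a real function $h=(h_1,h_2)$ of mean zero by
$$
\hat h(1)=-\frac a2\mathsf r-\frac{\hat N(1)-(\mathsf l\cdot\hat N(1))\mathsf r}{c_1-c},\qquad\hat h(j)=-(M(jk)-c)^{-1}\hat N(j),\quad j\ge2.
$$
Put $\varphi=\EE h+N$, $\psi=\psi^0+\varphi$ and $\Psi=\psi-cx_1$. By Proposition \ref{lin}(a) and Lemma \ref{thin},
\begin{equation}\label{approx}
\norm{h+a\mathsf r\cos kx_2}_{L^\infty}+\norm{\varphi+a\phi\cos kx_2}_{C^1}\le Ca^{7/4},\qquad|c-c_0|\le Ca^{3/4}.
\end{equation}
In $\Sigma_i$ we define
$$
\Phi_i=\frac{\Psi(x_1,x_2)-\Psi(b_i,x_2)}{U(b_i)-c}-h_i=x_1-b_i-h_i+q_i,
$$
where
$$
q_i=\frac1{U(b_i)-c}\int_{b_i}^{x_1}\big(U(y)-U(b_i)+\partial_1\varphi(y,x_2)\big)\,dy.
$$
Then $q_i=O(a^2)$ and $\partial_1\Phi_i=1+O(a)$. We define $\rho_i$ and $\rho=\sum_i\kappa_i\rho_i$ from $\Phi_i$ as in (ii), and we set
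$$
\mathcal T_0(N)=H*(\rho-\rho^0)-\EE h,\qquad\mathcal T_R(N)=\mathcal T_0(N)+R\mathcal Q.
$$
A fixed point of $\mathcal T_R$ solves \eqref{steady}. Furthermore, $(M(jk)-c)\hat h(j)+\hat N(j)$ vanishes for $j\ge2$ and equals $i\ell(N)\mathsf r$ for $j=1$. If $\ell(N)=0$, the function $(U(b_i)-c)h_i+\varphi(b_i,\cdot)$ is therefore constant. In that case $\Phi_i$ is an affine function of $\Psi$. So it suffices to find a fixed point with $\ell(N)=0$.

\textbf{Step 2: contraction.} The function $w=\rho_i-\mathbf 1_{\{x_1<b_i\}}$ is supported in $\Sigma_i$, with $\int|w|\,dx_1\le Ca$ and $\int w\,dx_1=h_i+O(a^2)$. Lemma \ref{thin} gives
$$
\norm{\mathcal T_0(N)}_{C^1}\le Ca^2\log(1/a).
$$
The map $\mathcal T_0$ is continuously differentiable. Denote by a dot the derivative in a direction of norm one. Then $|\dot c|\le C/a$. In $h$ the speed $c$ appears only in terms of size $a^{7/4}$, so $\norm{\dot h}_{L^\infty}+\norm{\dot\varphi}_{C^1}\le C$. It follows that $\dot q_i=O(a)$ and
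$$
\dot\rho_i=\frac{\partial_1\rho_i}{\partial_1\Phi_i}\dot\Phi_i=(-\partial_1\rho_i)\big(\dot h_i+O(a)\big).
$$
For each $x_2$, the function $-\partial_1\rho_i$ is a probability density in $x_1$, supported in $\Sigma_i$. Lemma \ref{thin} now gives $\norm{\dot{\mathcal T}_0}_{C^1}\le Ca\log(1/a)$.

The operator $\Delta^{-2}\operatorname{curl}\operatorname{div}$ maps $L^\infty$ to $C^1$, and it annihilates the parallel term $(U-c)^2e_2\otimes e_2$. The part of $\mathcal Q$ that is linear in $\varphi$ is $\Delta^{-2}((U-c)\partial_2\Delta\varphi-U''\partial_2\varphi)$. Using \eqref{approx}, we find
\begin{equation}\label{Q}
\norm{\mathcal Q-ak(G_k*Z)\sin kx_2}_{C^1}\le Ca^{7/4},\qquad\norm{\dot{\mathcal Q}}_{C^1}\le C.
\end{equation}
Thus, for $R\le a$, the map $\mathcal T_R$ sends the ball of radius $a^{7/4}$ into itself, with Lipschitz constant at most $a^{3/4}$. Its fixed point $N_R$ depends continuously on $s$.

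\textbf{Step 3: cancellation of the inertial growth.} The map $\mathcal T_0$ preserves functions that are even in $x_2$. Hence $N_0$ is even and $\ell(N_0)=0$ for every $s$. This settles the case $R=0$.

For $R>0$, the contraction estimate and \eqref{Q} give $\norm{N_R-N_0}_{C^1}\le CRa$. Consequently
$$
N_R-N_0=R\mathcal Q+\mathcal T_0(N_R)-\mathcal T_0(N_0)=Rak(G_k*Z)\sin kx_2+O(Ra^{7/4}),
$$
and so
$$
\ell(N_R)=-\frac{Rak}2\big(\mathcal I(s)+O(a^{3/4})\big).
$$
By Proposition \ref{lin}(d), this vanishes for some $s\in(1/2,1)$.

Finally, $\rho$ is a smooth function of $\Psi$ in each $\Sigma_i$ and is locally constant elsewhere. Elliptic regularity in \eqref{steady} then gives smoothness, with bounds that depend on $a$ but not on $R$ or $s$.
\end{proof}

In the frame of the wave the velocity is $u_*=\nabla^\perp\Psi$. It has a hyperbolic point away from the layers.

\begin{lem}\label{saddle}
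Let $a$ be small and $R\le R_0(a)$. There are a point $p=(p_1,0)$ with $p_1=x_c+O(a^{3/4})$, and numbers $\alpha,\mu$ with $\alpha,\ \mu/\sqrt a\in[1/C,C]$, with the following property. Put
$$
\xi_\pm=\alpha(x_1-p_1)\pm\mu x_2,\qquad\mathcal B=\{|\xi_+|,|\xi_-|\le a^3\},\qquad\mathcal A=\begin{pmatrix}0&\mu^2/\alpha\\\alpha&0\end{pmatrix}.
$$
Then $\rho_*$ is constant in $\mathcal B$, and in $\mathcal B$
\begin{equation}\label{hyp}
|u_*-\mathcal A(x-p)|\le Ca^5,\qquad|\nabla u_*-\mathcal A|\le Ca^{5/2}.
\end{equation}
\end{lem}
\begin{proof}
First let $R=0$, with any $s$. The function $\varphi+a\phi\cos kx_2$ is biharmonic in a neighborhood of $x_1=x_c$ that does not depend on $a$. By \eqref{approx}, it is $O(a^{7/4})$ in $C^3$ on a smaller neighborhood.

As $\Psi$ is even in $x_2$, we have $\partial_2\Psi=\partial_{12}\Psi=0$ on $x_2=0$. By Proposition \ref{lin}(c), $\partial_1\Psi(\cdot,0)=U-c+O(a)$ has a zero $p_1=x_c+O(a^{3/4})$. At this point
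$$
\partial_{11}\Psi=U'(x_c)+o(1)>0,\qquad\partial_{22}\Psi=ak^2\phi(x_c)+o(a)<0.
$$
We call these numbers $\alpha$ and $-\mu^2/\alpha$. Since $|x-p|\le Ca^{5/2}$ in $\mathcal B$, Taylor's formula gives \eqref{hyp}.

For $R>0$, compare with the wave for $R=0$ and the same $s$. By Step 3 the two relative velocities differ by $O(R)$ in $C^0$, and they are bounded by $C_a$ in $C^2$. So they differ by at most $a^5$ in $C^1$ if $R_0(a)$ is small.
\end{proof}

\section{Slow growth of perturbations}\label{S6}
We set
$$
\Lambda=a^{3/4},\qquad\epsilon_T=e^{-2\Lambda T},\qquad\sigma=\tfrac12\cos x_1\,(1+\sin kx_2).
$$
Fix a smooth function $0\le\chi\le1$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We use Lemma \ref{prop} with a constant $A=A(a)$ that covers all pairs $(\rho_*+\tilde\sigma,\psi_*)$ with $|\tilde\sigma|\le1$, and also their products with $\chi(|x_2|-L)$ for $L\ge1$. Symmetric data in $C_b^\infty$ that obey this bound are called \emph{admissible}.

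\begin{prop}[Persistence of the wave]\label{stab}
Let $a$ be small, $R\le R_0(a)$ and $T\ge T_0(a)$. In the frame of the wave, the solution of \eqref{R} with data $(\rho_*+\epsilon_T\sigma,\psi_*)$ satisfies
$$
\norm{u(t)-u_*}_{C^1}\le a^5,\qquad0\le t\le T.
$$
\end{prop}
\begin{proof}
The solution is periodic in $x_2$, and integrals are taken over one period. Put $V=u-u_*$ and $\epsilon=\epsilon_T$. We argue by continuity under the assumption
\begin{equation}\label{boot}
\norm V_{L^\infty}\le a/(4T).
\end{equation}
Let $\rho_i$ and $\tilde\sigma$ be the transports of $\rho_{*i}$ and $\sigma$ by $u$. Put
$$
w_i=\rho_i-\rho_{*i},\qquad w=\sum_i\kappa_iw_i,\qquad\varrho=\rho-\rho_*=w+\epsilon\tilde\sigma,\qquad V=\St w+g.
$$
In $\Sigma_i$ we have $u\cdot\nabla\Phi_i=V\cdot\nabla\Phi_i$. By \eqref{boot}, $\Phi_i$ changes by at most $a/2$ along a trajectory while it is in $\Sigma_i$. Hence $w_i$ is supported in $\{|\Phi_i|\le a\}$, which lies in the interior of $\Sigma_i$.

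\textbf{Step 1: the inertial error.} Let $f=V-\St\varrho$, which vanishes if $R=0$. Since $\partial_t\varrho=-\nabla\cdot(u\varrho+V\rho_*)$, for $R>0$ we have, up to a gradient,
$$
R\partial_tf-\Delta f=-R\operatorname{div}(u\otimes V+V\otimes u_*)+R\,\St\nabla\cdot(u\varrho+V\rho_*).
$$
The right-hand side has $H^{-1}$ norm at most $C_aR(\norm f_{L^2}+\norm\varrho_{L^2})$. The field $f$ is divergence free and has zero mean in $x_1$. Testing with $f$ and using Poincar\'e's inequality, for small $R$ we get
$$
R\frac d{dt}\norm f_{L^2}^2+\frac12\norm f_{L^2}^2\le C_aR^2\norm\varrho_{L^2}^2.
$$
Since $f(0)=-\epsilon\St\sigma$ and $g=f+\epsilon\St\tilde\sigma$, it follows that
\begin{equation}\label{g}
\norm{g(t)}_{L^2}\le C_a\epsilon+C_aR\sup_{\tau\le t}\norm{w(\tau)}_{L^2}.
\end{equation}

\textbf{Step 2: the functional.} Let $\Theta^{-1}:[0,1]\to[-1,1]$ be the continuous inverse of $\Theta$. Define
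$$
d_i=\int_{\rho_{*i}}^{\rho_i}\big(\Phi_i-a^2\Theta^{-1}(r)\big)\,dr,\qquad D=\sum_i\int_{\Sigma_i}d_i\,dx,
$$
$$
\eta_i=\int_0^\pi w_i\,dx_1,\qquad m_i=\int_0^\pi|w_i|\,dx_1.
$$
For $r$ between $\rho_{*i}$ and $\rho_i$, the integrand in $d_i$ has the sign of $w_i$. Its modulus is at least $a^2|r-\rho_{*i}|/\norm{\Theta'}_{L^\infty}$. Thus $d_i\ge a^2w_i^2/C$.

We also need a bound that is uniform in $a$. Fix $x_2$, and let $J_r$ be the set of $x_1$ for which $r$ lies between $\rho_{*i}$ and $\rho_i$. Since $\partial_1\Phi_i\ge1/2$,
$$
\int d_i\,dx_1=\int_0^1\!\!\int_{J_r}|\Phi_i-a^2\Theta^{-1}(r)|\,dx_1dr\ge\frac18\int_0^1|J_r|^2dr\ge\frac{m_i^2}8.
$$
Altogether,
\begin{equation}\label{coer}
\sum_i\norm{m_i}_{L^2}^2\le8D,\qquad\sum_i\norm{w_i}_{L^2}^2\le C_aD.
\end{equation}
The function $\rho_i$ is transported, and $\Phi_i=a^2\Theta^{-1}(\rho_{*i})$ wherever $\nabla\rho_{*i}\ne0$. Hence we have the exact identity
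\begin{equation}\label{d}
(\partial_t+u\cdot\nabla)d_i=w_i\,V\cdot\nabla\Phi_i.
\end{equation}

\textbf{Step 3: reduction to the interfaces.} Let $W_i=-\partial_2\EE\eta(b_i,\cdot)$. By Lemma \ref{thin} and \eqref{coer},
\begin{equation}\label{red}
\Big\|\sup_{|x_1-b_i|\le5a}\big(|(\St w)_1-W_i|+a|\St w|\big)\Big\|_{L^2(dx_2)}\le Ca\log(1/a)\sqrt D.
\end{equation}
Write $\mathcal R=Ca\log(1/a)\sqrt D+C_a\norm g_{L^2}$, with constants that may change. We integrate \eqref{d} and use $\nabla\Phi_i=e_1+O(a)$. As $\int\eta_i\partial_2\eta_i\,dx_2=0$, we obtain
\begin{equation}\label{D}
D'=\sum_i\int\eta_iW_i\,dx_2+r_0=-\int\eta\cdot\partial_2(M-c)\eta\,dx_2+r_0,\qquad|r_0|\le\mathcal R\sqrt D.
\end{equation}
Next, integrating $\partial_tw_i+\nabla\cdot(uw_i)=-V\cdot\nabla\rho_{*i}$ in $x_1$ gives
$$
\partial_t\eta_i+\partial_2\int u_2w_i\,dx_1=\int(-\partial_1\rho_{*i})\,V\cdot\frac{\nabla\Phi_i}{\partial_1\Phi_i}\,dx_1.
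$$
In $\Sigma_i$ we have $u_2=U(b_i)-c+O(a)$. Also, $-\partial_1\rho_{*i}$ is a probability density in $x_1$, bounded by $C_a$. By \eqref{coer} and \eqref{red},
\begin{equation}\label{eta}
\partial_t\eta+\partial_2(M-c)\eta=r_1,\qquad\norm{r_1}_{H^{-1}}\le\mathcal R.
\end{equation}

\textbf{Step 4: the energy estimate.} Let $P$ be the multiplier of Proposition \ref{lin}(b), with $P(0)=I$, and let
$$
E=D+\frac12\int\eta\cdot(P-I)\eta\,dx_2.
$$
Since $k$ is large, \eqref{coer} gives $D/2\le E\le2D$. The operator $P-I$ is bounded from $L^2$ to $H^1$. By \eqref{D} and \eqref{eta},
$$
E'\le-\int\eta\cdot\partial_2P(M-c)\eta\,dx_2+\mathcal R\sqrt D.
$$
The integral vanishes, because $P(M-c)$ is self-adjoint and commutes with $\partial_2$. Using \eqref{g} and $E(0)=0$, we find that $y(t)=\sup_{\tau\le t}\sqrt{E(\tau)}$ satisfies
$$
y(t)\le\int_0^t\big[(Ca\log(1/a)+C_aR)\,y+C_a\epsilon\big]\,d\tau.
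$$
For $a$ small and $R\le R_0(a)$, the coefficient of $y$ is at most $\Lambda$. Therefore $y\le C_a\epsilon e^{\Lambda t}$, and
$$
\norm{V(t)}_{L^2}\le C_ae^{-\Lambda T}.
$$
Lemma \ref{prop} bounds $V$ in $C^{1,1/2}$. By interpolation, $\norm V_{C^1}$ is exponentially small in $T$. For $T\ge T_0(a)$ this improves \eqref{boot} and proves the claim.
\end{proof}

\section{Exponential growth on long time intervals}\label{S7}
We now fix $a$ so small that all of the above holds and $160\Lambda\le\mu$ for every wave.

\begin{prop}\label{main}
There are $R_0,T_0,L_0,\lambda>0$ such that the following holds for $0\le R\le R_0$ and $T\ge T_0$. If admissible data agree with $(\rho_*+\epsilon_T\sigma,\psi_*)$ for $|x_2|\le L_0T$, then the solution of \eqref{R} satisfies
$$
\norm{\nabla\rho(t)}_{L^2(B_1(p+cte_2))}\ge e^{\lambda T},\qquad T/2\le t\le T.
$$
\end{prop}
\begin{proof}
\textbf{Step 1: the velocity.} We compare with the periodic solution of Proposition \ref{stab}. If $L_0$ is large, Lemma \ref{prop}(ii) shows that the two velocities differ by at most $e^{-T}$ for $t\le T$ and $|x_2|\le|c|T+2$. By interpolation with the $C^{1,1/2}$ bound, they differ by at most $a^5$ in $C^1$ there. We pass to the frame of the wave. Then \eqref{hyp} holds in $\mathcal B$ with $u(t)$ in place of $u_*$, for all $t\le T$.

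\textbf{Step 2: particles that stay near the saddle.} In $\mathcal B$ the trajectories satisfy
$$
\dot\xi_\pm=\pm\mu\xi_\pm+O(a^5).
$$
The right-hand side has Lipschitz constant in $\xi$ at most $\mu+Ca^2\le5\mu/4$. Since $\mu a^3\gg a^5$, trajectories can leave the half-size box $\{|\xi_\pm|\le a^3/2\}$ only through the sides $\xi_+=\pm a^3/2$, and they cross these sides transversally.

Consider a segment $\xi_-=\text{const}$ of the half-size box. The points that exit before time $T+1$ through each of the two sides form disjoint, nonempty, relatively open sets. (For this argument we extend $u$ by $u(T)$ after time $T$.) By connectedness, some point of the segment stays in the half-size box during $[0,T]$. All points at $\xi$-distance at most $\frac12a^3e^{-5\mu t/4}$ from it then stay in $\mathcal B$ during $[0,t]$.

The Jacobian of $x\mapsto\xi$ has modulus $2\alpha\mu\le1$. By Fubini's theorem, the particles that stay in $\mathcal B$ during $[0,t]$ have area at least $a^6e^{-5\mu t/4}$.

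\textbf{Step 3: the gradient.} Let $F=-\partial_1\rho\,\partial_2\rho$. Differentiating the transport equation and using $\nabla\cdot u=0$, we get
$$
(\partial_t+u\cdot\nabla)F=\partial_1u_2\,(\partial_2\rho)^2+\partial_2u_1\,(\partial_1\rho)^2.
$$
In $\mathcal B$ we have $\partial_1u_2=\alpha+O(a^{5/2})$ and $\partial_2u_1=\mu^2/\alpha+O(a^{5/2})$. So the right-hand side is at least $\frac74\mu|F|$ there.

At time zero, $\rho_*$ is constant in $\mathcal B$ and $\partial_1\sigma<0<\partial_2\sigma$. Hence $F\ge\epsilon_T^2/C$ in $\mathcal B$. The flow preserves area and $|\nabla\rho|^2\ge2F$. For $T/2\le t\le T$ we conclude that
$$
\int_{\mathcal B}|\nabla\rho(t)|^2dx\ge\frac{a^6}C\epsilon_T^2e^{\mu t/2}\ge\frac{a^6}Ce^{(\mu/4-4\Lambda)T}\ge e^{\mu T/5},
$$
provided $T_0$ is large. We take for $10\lambda$ a positive lower bound for $\mu$.
\end{proof}

\section{Growth for all time}\label{S8}
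\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
Fix $R\in(0,R_0]$ for \eqref{B}, and $R=0$ for the Stokes-transport system.

The periodic data $(\rho_*+\epsilon_T\sigma,\psi_*)$ satisfy the hypothesis of Proposition \ref{main}, and they are bounded in every $C^m$. Subtracting the mean from the density does not affect \eqref{R}, and it makes the pressure periodic. The rescaling \eqref{scale} then gives Theorem \ref{T2}.

For Theorem \ref{T1}, let $T_n=2^n$ and $L_n=L_0T_n$. Choose $y_n\in2\pi\mathbb Z$ with $|y_n-4L_n|\le2\pi$. For $n\ge n_0$, with $n_0$ large, the intervals $|x_2-y_n|\le L_n+1$ are disjoint. We take
$$
\rho_0=\rho_*+\sigma\sum_{n\ge n_0}\epsilon_{T_n}\,\chi(|x_2-y_n|-L_n),\qquad\psi_0=\psi_*.
$$
The sum decays exponentially in $|x_2|$, with all its derivatives. After a vertical translation by $y_n$, Proposition \ref{main} applies with $T=T_n$. It gives the lower bound $e^{\lambda t}$ for $T_n/2\le t\le T_n$, and these intervals cover all large times.

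The upper bound follows from the Lipschitz bound in Lemma \ref{prop}. Finally we rescale by \eqref{scale}. The factor there can be taken arbitrarily small, which makes the data small.\qed

\subsection{Proof of Theorem \ref{T3}}
\textbf{Step 1: the Cauchy problem.} Data in $\mathcal H^m$ give a unique global solution in $C([0,\infty);H^m)$. On bounded time intervals its norm is controlled by that of the data. For \eqref{B} in the plane this is the theorem of \cite{Ch,HL}, and the a priori estimates in $\Omega$ are the same. Indeed, energy estimates bound $v$ in $L^2$ and $\operatorname{curl}v$ in $L^4$, hence $v$ in $L^\infty$. Duhamel's formula then bounds $\operatorname{curl}v$ in $C^{1/4}$, so $v$ is Lipschitz and higher norms propagate. For the Stokes-transport system the Lipschitz bound follows from \eqref{ker}.

The $L^2$ estimate for differences, together with interpolation, shows that the map from the data to $\theta\in C([0,T];H^1)$ is continuous.

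Let $\tau_y$ denote vertical translation by $y$. Let $z,z'$ be data, with densities $\theta,\theta'$, and let $\theta^y$ be the density for the datum $z+\tau_yz'$. The sum of the solutions for $z$ and $\tau_yz'$ solves the system up to cross terms. These tend to zero in $C([0,T];L^2)$ as $y\to\infty$. The same difference estimate gives $\theta^y-\theta-\tau_y\theta'\to0$ in $C([0,T];H^1)$. Hence, uniformly on $[0,T]$,
\begin{equation}\label{dec}
\norm{\nabla\theta^y(t)}_{L^2}^2\longrightarrow\norm{\nabla\theta(t)}_{L^2}^2+\norm{\nabla\theta'(t)}_{L^2}^2.
\end{equation}

\textbf{Step 2: small pieces with large growth.} Choose $\beta<\beta'<2/3$, and put
$$
T_n=2^{n\beta'},\qquad R_n=2^{-n}T_n,\qquad\chi_n=\chi(|x_2|-L_0T_n).
$$
Take the wave with $R=R_n$ for \eqref{B}, and the wave with $R=0$ for the Stokes-transport system. Define
$$
z_n=R_n\big(\chi_n(\rho_*+\epsilon_{T_n}\sigma),\ \nabla^\perp(\chi_n\psi_*)\big),
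$$
omitting the velocity in the second case. By Proposition \ref{wave}(i), for every $j$,
$$
\norm{z_n}_{H^j}\le C_jR_nT_n^{1/2}=C_j2^{-n(1-3\beta'/2)},
$$
which is summable. Let $\theta_n$ be the density for the datum $z_n$. By Proposition \ref{main} and \eqref{scale}, for large $n$,
\begin{equation}\label{piece}
\norm{\nabla\theta_n(t)}_{L^2}\ge R_ne^{\lambda T_n}\ge e^{t^\beta}+1,\qquad2^{n-1}\le t\le2^n.
\end{equation}

\textbf{Step 3: superposition.} Let $z\in\mathcal H^m$ be arbitrary, and let $n_0$ be large. Write $\theta^{(N)}$ for the density with datum $z+\sum_{n=n_0}^N\tau_{y_n}z_n$. By \eqref{dec}, we can choose the $y_N$ one after another so that
$$
\norm{\nabla\theta^{(N)}(t)}_{L^2}^2\ge\norm{\nabla\theta^{(N-1)}(t)}_{L^2}^2+\norm{\nabla\theta_N(t)}_{L^2}^2-2^{-N},\qquad t\le2^N.
$$
For $N\ge n$ and $t\le2^n$ this gives $\norm{\nabla\theta^{(N)}(t)}_{L^2}^2\ge\norm{\nabla\theta_n(t)}_{L^2}^2-1$.

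The series of data converges in $\mathcal H^m$, so we can let $N\to\infty$. By \eqref{piece}, the limiting solution satisfies $\norm{\nabla\theta(t)}_{L^2}>e^{t^\beta}$ for all $t\ge2^{n_0}$. Its datum tends to $z$ as $n_0\to\infty$, which proves density.

Finally, for each $j$ consider the set of data such that $\norm{\nabla\theta(t)}_{L^2}>e^{t^\beta}$ for some $t>j$. It is open by Step 1, and we have just shown that it is dense. The intersection of these sets is the residual set in the statement.\qed

\end{document}
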